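\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,tikz-cd}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{qn}[thm]{Question}
\newtheorem{warning}[thm]{Warning}
\numberwithin{equation}{thm}

\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Sm}{\mathbf{Sm}}
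\newcommand{\Shv}{\mathbf{Shv}}
\newcommand{\MS}{\mathbf{MS}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\Hdg}{\mathbf{Hdg}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\Nis}{\mathrm{Nis}}
\newcommand{\LA}{L_{\A^1}}
\newcommand{\Le}{L_{\et}}
\newcommand{\Xb}{\overline{X}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\gh}{gh}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title{The non-homotopy invariant part of a motive is \'etale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every motivic spectrum $E$ in the sense of Annala, Hoyois and Iwasa, over any quasi-compact quasi-separated scheme, the fibre of $E\to \LA E$ satisfies \'etale descent. For $p$-torsion objects in characteristic $p$ there is a converse, so that the category of Morel and Voevodsky is the quotient of all motivic spectra by the \'etale ones. With finite coefficients, we compute \'etale motivic homology as cohomology with compact supports, at all primes. This determines the logarithmic Suslin homology with finite coefficients of the complement of a normal crossing divisor. For the affine line over a finite field one finds a ring of automatic sequences.
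\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth affine curve over a perfect field $k$, with smooth compactification $\Xb$ and boundary $D$. Maps from $X$ to commutative algebraic groups are governed by the generalized Jacobians of $(\Xb,nD)$, for $n\geq 1$. Each of them is an extension of a fixed semi-abelian variety by a unipotent group. The Voevodsky motive of $X$ records the semi-abelian variety and loses the unipotent groups \cite{SV}, because it is built by contracting $\A^1$.

The logarithmic motives of Binda, Park and {\O}stv{\ae}r \cite{BPO} retain this information. In characteristic zero, Binda, Merici and Saito \cite{BMS} attach to each of them a derived Albanese $L\Alb^{\log}$. For a smooth variety $X=\Xb-D$ of dimension $d$, they show that $L\Alb^{\log}(X)$ differs from its homotopy invariant counterpart by a complex of pro-vector groups. After Serre duality, their formula reads
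\[
\pi_iL\Alb^{\log}(X)\cong \text{``}\varprojlim_n\text{''}\,H^{d-i}(\Xb,\Omega^d(-nD))\otimes_k\G_a\qquad (i\geq 2).
\]
The new contribution has two features. Being coherent, it does not distinguish the Nisnevich topology from the \'etale topology. And it is a cohomology with compact supports.

The Albanese sees only a small part of a motive, and one would like to describe \emph{everything} that is lost by contracting $\A^1$. In this paper we show that both features belong to the motive itself. The first holds for every cohomology theory over every base. The second holds with finite coefficients.

We work in the category $\MS_S$ of motivic spectra of Annala, Hoyois and Iwasa \cite{AHI1,AHI2}. By a theorem of Park \cite{Park}, it is equivalent to the stable category of logarithmic motivic spectra of \cite{BPO2}. It contains the Morel--Voevodsky category $\SH(S)$ as the subcategory of $\A^1$-invariant objects, with localization functor $\LA$. We call $E$ \emph{$\A^1$-acyclic} if $\LA E=0$. We write $\Le$ for the localization onto the subcategory $\MS_S^{\et}$ of objects satisfying \'etale hyperdescent.

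\begin{thm}[Theorem \ref{thm:descent} and Corollary \ref{cor:gluing}]\label{thm:intro1}
Over a quasi-compact quasi-separated scheme $S$, every $\A^1$-acyclic motivic spectrum satisfies \'etale descent. If $S$ is noetherian of finite dimension, it satisfies \'etale hyperdescent, and for every $E\in\MS_S$ the square
\[
\begin{tikzcd}
E\ar[r]\ar[d]&\LA E\ar[d]\\
\Le E\ar[r]&\Le\LA E
\end{tikzcd}
\]
is cartesian. In particular, $\LA$ and $\Le$ are jointly conservative.
\end{thm}

No orientation, boundedness or reciprocity is assumed, and no prime is inverted. The theorem reconstructs $\MS_S$ from $\SH(S)$, $\MS_S^{\et}$ and the functor $\Le$ between them. In characteristic $p$ it has a converse.

\begin{thm}[Theorem \ref{thm:charp}]\label{thm:intro2}
Let $S$ be a noetherian $\F_p$-scheme of finite dimension. A motivic spectrum $E$ with $E[1/p]=0$ is $\A^1$-acyclic if and only if it satisfies \'etale hyperdescent. Thus, on $p$-power torsion objects,
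\[
\SH(S)\simeq \MS_S/\MS_S^{\et}.
\]
\end{thm}

The second feature concerns the homology $X_+\otimes E$ of a smooth scheme $X$. For projective $X$ this is computed by Atiyah duality \cite{AHI2}. For open $X$ the usual argument relies on the localization theorem, which uses homotopy invariance. We show that the extension by zero of SGA~4 can take its place.

\begin{thm}[Theorem \ref{thm:compact}]\label{thm:intro3}
Let $S$ be noetherian of finite dimension. Let $m\geq1$ be such that the residue fields of $S$ have bounded $\ell$-cohomological dimension for all primes $\ell\mid m$. Let $e\colon X\to P$ be an \'etale morphism of finite type, with $P$ smooth and projective over $S$. For $E\in\MS_S^{\et}$ with $E[1/m]=0$ and $Y\in\Sm_S$, there is a natural equivalence
\[
\map\bigl(Y_+,\Le(X_+\otimes E)\bigr)\simeq \Gamma_{\et}\bigl(P\times_SY,\ e_!(\Sigma^{\Omega_{X/S}}E_X)_0\bigr).
\]
If $E$ is $\A^1$-acyclic, $\Le$ can be omitted.
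\end{thm}

Here $(-)_0$ is the underlying sheaf of spectra and $\Sigma^{\Omega_{X/S}}$ is the Thom twist. The integer $m$ need not be invertible on $S$. Every smooth scheme is Zariski locally \'etale over a projective space, so the formula applies to a set of generators, with no use of resolution of singularities.

As an application, let $H\in\MS_k$ be Voevodsky's motivic cohomology spectrum, and define the \emph{logarithmic Suslin homology} of $X\in\Sm_k$ by
\[
h_i(X,\Z/m)=\pi_i\map_{\MS_k}(1,X_+\otimes H/m).
\]
The tensor product is taken in $\MS_k$. In $\SH(k)$ the same expression defines ordinary motivic homology.

\begin{thm}[Theorems \ref{thm:suslin} and \ref{thm:line}]\label{thm:intro4}
Let $k$ be a perfect field. Let $j\colon X\hookrightarrow\Xb$ be the complement of a simple normal crossing divisor in a smooth projective variety of dimension $d$. For all $m\geq1$ and all $i$,
\[
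h_i(X,\Z/m)\cong H^{2d-i}_{\Nis}(\Xb,j_!\Z/m(d)).
\]
If $k$ is finite of characteristic $p$, the reduced homology of $\A^1$ with $\Z/p$-coefficients is concentrated in degree $0$. There it is the ring of $p$-automatic functions $\{n\geq1: p\nmid n\}\to k$.
\end{thm}

Theorem \ref{thm:intro1} was known for particular theories, for reasons specific to them. For algebraic $K$-theory, van der Kallen \cite{vdK} deduced descent for the groups $NK_*$ from their structure of module over the big Witt vectors. The square that glues $K$-theory from homotopy $K$-theory and topological cyclic homology is of the same kind, and Elmanto and Morrow \cite{EM} use it to construct motivic cohomology in equal characteristic. Burghardt \cite{Bur} proved that integers invertible on $S$ act invertibly on the reduced motive of $\A^1$; see also \cite{Chen}. We are not aware of an earlier descent statement for arbitrary motivic spectra.

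Our proof rests on one geometric observation. If $Y'\subset\A^1_Y$ is finite \'etale over $Y$, then $\P^1_Y-Y'$ has non-constant regular functions, and yet it differs from $\P^1_Y$ only by an object induced from $Y'$. It follows that the class $[1]-[0]$ of $\A^1$ is a transfer from $Y'$. The principle that surjective transfers imply descent is a familiar one, used in this form in \cite{CMNN}. Theorem \ref{thm:intro3} combines the ambidexterity theorem of \cite{AHI2} with proper base change. The remark that proper base change controls henselian schemes in characteristic $p$ is due to Bhatt; see \cite{Dev}. Six functors for $\MS$ are the subject of the recent preprint \cite{Six}, which we do not use.

\subsection{Outline}
Section \ref{sec:recall} recalls motivic spectra and the three results about them that we quote. In Section \ref{sec:descent} we prove Theorems \ref{thm:intro1} and \ref{thm:intro2}, and in Section \ref{sec:compact} we prove Theorem \ref{thm:intro3}. Section \ref{sec:suslin} treats Suslin homology and the affine line, and ends with two questions. Appendix \ref{sec:appendix} collects standard facts on \'etale hypersheaves.

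\begin{warning}
All our statements are $\P^1$-stable. We do not prove their analogues in the category of effective log motives used in \cite{BMS}. The restriction to finite coefficients in Theorem \ref{thm:intro4} is necessary: see Proposition \ref{prop:rational}.
\end{warning}

\section{Motivic spectra and their localizations}\label{sec:recall}

Base schemes are quasi-compact and quasi-separated, and $\Sm_S$ is the category of smooth $S$-schemes of finite presentation. We evaluate presheaves on henselizations, and on other cofiltered limits, by passing to the colimit. Mapping spectra are denoted by $\map$.

\subsection{The category $\MS_S$}
We follow \cite{AHI1,AHI2}, with the Nisnevich topology. Put $T=\P^1/\infty$. A \emph{lax spectrum} is a symmetric $T$-spectrum $(E_q)_{q\geq0}$ of Nisnevich sheaves of spectra on $\Sm_S$. It is a \emph{motivic spectrum} if the following conditions hold:
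\begin{enumerate}
\item[(M1)] the bonding maps identify $E_q(Y)$ with the fibre of $\infty^*\colon E_{q+1}(\P^1_Y)\to E_{q+1}(Y)$;
\item[(M2)] each $E_q$ sends the blow-up square of a closed immersion in $\Sm_S$ to a cartesian square.
\end{enumerate}
Motivic spectra form a full subcategory $\MS_S$ of lax spectra. It is stable and presentably symmetric monoidal, and $T$ is invertible in it. For $q\in\Z$ we have the \emph{levels} $E_q(Y)=\map(Y_+,T^q\otimes E)$. The objects $T^q\otimes Y_+$ are compact generators, so colimits are computed levelwise and sectionwise.

A morphism $f\colon S'\to S$ induces an adjunction $(f^*,f_*)$, and $f_*$ preserves colimits since $f^*$ preserves compact generators. We also write $E_{S'}$ for $f^*E$. If $f$ is smooth, $f^*$ is levelwise restriction and has a left adjoint $f_\sharp$, which satisfies the projection formula. A vector bundle $\mathcal V$ has an invertible Thom spectrum, and $\Sigma^{\mathcal V}$ denotes the tensor product with it.

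Let $\cR=\cR_S$ be the cofibre of the zero section $1\to\A^1_+$, and let $u\colon1\to\cR$ be induced by the section $1$ of $\A^1$. We use the following results.

\begin{thm}\label{thm:quoted}
\begin{enumerate}
\item \textup{($\P^1$-homotopy invariance \cite{AHI1})} The sections $0$ and $\infty$ induce homotopic maps $1\to\P^1_+$ in $\MS_S$.
\item \textup{(Ambidexterity \cite{AHI2})} If $f$ is smooth and projective, there is a natural equivalence $f_\sharp\simeq f_*\Sigma^{\Omega_f}$.
\item \textup{(Burghardt \cite{Bur})} An integer that is invertible on $S$ acts invertibly on $\cR_S$.
\end{enumerate}
\end{thm}

\subsection{Acyclic objects}
A motivic spectrum is $\A^1$-invariant if and only if it is right orthogonal to the compact objects $\cR\otimes T^q\otimes Y_+$. Hence the category $\cN_S$ of $\A^1$-acyclic objects is the localizing subcategory that they generate. It is a tensor ideal, and $\LA\colon\MS_S\to\MS_S$ preserves colimits.

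\begin{defn}
An object $F\in\MS_S$ is a \emph{weak $\cR$-module} if $u\otimes F\colon F\to\cR\otimes F$ admits a retraction.
\end{defn}

\begin{lemma}\label{lem:modules}
The weak $\cR$-modules generate $\cN_S$ as a localizing subcategory. For any morphism $f$, both $f^*$ and $f_*$ preserve weak $\cR$-modules and $\A^1$-acyclic objects.
\end{lemma}

\begin{proof}
A weak module $F$ is a retract of $\cR\otimes F$, so it lies in $\cN_S$. The multiplication of $\A^1$ induces a map $\cR\otimes\cR\to\cR$ retracting $u\otimes\cR$. So each $\cR\otimes E$ is a weak module, and these generate. The functor $f^*$ preserves weak modules because it is monoidal and preserves $u$. For $f_*F$, a retraction is given by $\cR\otimes f_*F\to f_*(\cR\otimes F)\to f_*F$. Finally, both functors are exact and preserve colimits.
\end{proof}

\subsection{\'Etale objects}
We call $E$ \emph{\'etale} if all its levels restrict to \'etale hypersheaves on every $Y\in\Sm_S$. Such objects form a reflective subcategory $\MS_S^{\et}$, with localization functor $\Le$. They are preserved by $f_*$, and by $f^*$ if $f$ is smooth. The internal Hom from any object to an \'etale object is \'etale, as one checks on generators. Thus $\Le$ is compatible with the tensor product, and it commutes with $\Sigma^{\mathcal V}$.

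\section{\'Etale descent for acyclic objects}\label{sec:descent}

\subsection{The unit of the affine line is a transfer}

\begin{lemma}\label{lem:key}
Let $Y$ be an affine scheme. Let $Q\in\cO(Y)[y]$ be monic of degree $n\geq1$, with $Q(0)$ invertible. Assume that $Y'=\{Q=0\}\subset\A^1_Y$ is \'etale over $Y$, and let $\pi\colon Y'\to Y$ be the projection. Then every weak $\cR$-module $F\in\MS_Y$ is a retract of $\pi_*F'$ for some $F'\in\MS_{Y'}$.
\end{lemma}

\begin{proof}
The open subscheme $V=\P^1_Y-Y'$ contains the sections $0$ and $\infty$. Let $\delta\colon1\to V_+$ be the difference $[\infty]-[0]$. The function
\[
h=\frac{y^n}{Q(y)}\colon V\longrightarrow\A^1_Y
\]
is regular, with $h(0)=0$ and $h(\infty)=1$. So $u$ is the composite of $\delta$ with the map $V_+\to\cR$ induced by $h$. By Theorem \ref{thm:quoted}(1), the composite of $\delta$ with $V_+\to(\P^1_Y)_+$ is zero. Hence $\delta$, and therefore $u$, factors through $(\P^1_Y/V)[-1]$.

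The diagonal $\Delta$ is open and closed in $Y'\times_YY'$, which is closed in $\P^1_{Y'}$. Let $W\subset\P^1_{Y'}$ be the complement of $(Y'\times_YY')-\Delta$. The map $W\to\P^1_Y$ is \'etale, and the preimage of $Y'$ is $\Delta\cong Y'$. By Nisnevich excision, $\P^1_Y/V\simeq W/(W-\Delta)$. Since $W$ is a smooth $Y'$-scheme, this object is in the image of $\pi_\sharp$.

We have shown that $u$ factors through $\pi_\sharp M$ for some $M\in\MS_{Y'}$. The identity of $F$ factors through $u\otimes F$, hence through
\[
\pi_\sharp M\otimes F\simeq\pi_\sharp(M\otimes\pi^*F)\simeq\pi_*(M\otimes\pi^*F).
\]
The last equivalence is Theorem \ref{thm:quoted}(2).
\end{proof}

Let $S$ be noetherian of finite dimension, and let $E\in\cN_S$. By Theorem \ref{thm:quoted}(3), each prime $\ell$ acts invertibly on $E_{S[1/\ell]}$. Hence the restriction of each level of $E$ to each $Y\in\Sm_S$ is of type (a) in the sense of Appendix \ref{sec:appendix}. This is our only use of Theorem \ref{thm:quoted}(3).

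\begin{prop}\label{prop:modules}
If $S$ is noetherian of finite dimension, every weak $\cR$-module $F\in\MS_S$ is \'etale.
\end{prop}

\begin{proof}
Fix $q$ and $Y\in\Sm_S$, and let $\cF$ be the restriction of $F_q$ to $Y_{\Nis}$. Let $R$ be the henselization of an \'etale $Y$-scheme at a point, and let $R'/R$ be a connected finite \'etale Galois extension with group $G$.

Lift a non-zero primitive element of the residue field extension. This gives $R'=R[y]/(Q)$ with $Q$ monic and $Q(0)\in R^\times$. We spread $Q$ out to an affine \'etale neighbourhood and apply Lemma \ref{lem:key} there. It follows that the functor $B\mapsto\pi_t\cF(B)$ on finite \'etale $R$-algebras is a retract of a functor of the form $B\mapsto\pi_tF'_q(B\otimes_RR')$.

The augmented \v Cech complex of the latter functor for the cover $R\to R'$ is contractible, since this cover acquires a section over $R'$. So the complex
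\[
0\to\pi_t\cF(R)\to\pi_t\cF(R')\to\pi_t\cF(R'\otimes_RR')\to\cdots
\]
is exact. In other words, $H^s(G,\pi_t\cF(R'))$ is $\pi_t\cF(R)$ for $s=0$ and vanishes for $s>0$. Passing to the colimit over $R'$, we get the same values for
\[
H^s\bigl(\mathrm{Gal}(R^{sh}/R),\pi_t\cF(R^{sh})\bigr)=H^s_{\et}(\Spec R,\pi_t^{\et}\cF).
\]
By the spectral sequence of Lemma \ref{lem:ss}, the map from $\cF$ to its \'etale hypersheafification is an equivalence on $R$. The rings $R$ give a conservative family of stalks on $Y_{\Nis}$, so $\cF$ is an \'etale hypersheaf.
\end{proof}

\begin{thm}\label{thm:descent}
Let $E\in\cN_S$. Then the levels of $E$ satisfy \'etale descent. If $S$ is noetherian of finite dimension, then $E\in\MS_S^{\et}$.
\end{thm}

\begin{proof}
Suppose first that $S$ is noetherian of finite dimension. The \'etale objects of $\cN_S$ are closed under shifts and cofibres. By Lemma \ref{lem:ss}, case (a), they are closed under direct sums. They include the weak $\cR$-modules by Proposition \ref{prop:modules}, so they exhaust $\cN_S$ by Lemma \ref{lem:modules}.

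In general, let $Y'\to Y$ be an \'etale surjection in $\Sm_S$. By noetherian approximation, it is the base change of an \'etale surjection $Y_0'\to Y_0$ in $\Sm_{S_0}$ along a morphism $f\colon S\to S_0$, with $S_0$ of finite type over $\Z$. The value of $E_q$ on the \v Cech nerve of the first map is the value of $(f_*E)_q$ on that of the second. Since $f_*E\in\cN_{S_0}$ by Lemma \ref{lem:modules}, the first case applies.
\end{proof}

\subsection{Gluing}
For the rest of the section, $S$ is noetherian of finite dimension. By Theorem \ref{thm:descent}, $\cN_S$ is contained in $\MS_S^{\et}$, and colimits of its objects are the same in $\MS_S$ and in $\MS_S^{\et}$. So $\cN_S$ is also the kernel of the $\A^1$-localization of $\MS_S^{\et}$.

\begin{cor}\label{cor:gluing}
For every $E\in\MS_S$, the square of Theorem \ref{thm:intro1} is cartesian. The functor
\[
E\longmapsto(\LA E,\ \Le E,\ \Le E\to\Le\LA E)
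\]
is an equivalence from $\MS_S$ to the category of triples $(A,B,\varphi)$, where $A\in\SH(S)$, $B\in\MS_S^{\et}$, and $\varphi\colon B\to\Le A$ has $\A^1$-acyclic fibre.
\end{cor}

\begin{proof}
Let $N$ be the fibre of $E\to\LA E$. The map between the horizontal fibres of the square is $N\to\Le N$, which is an equivalence by Theorem \ref{thm:descent}.

Given a triple, put $E=A\times_{\Le A}B$. The fibre of $E\to A$ is that of $\varphi$, so $\LA E\simeq A$. The fibre of $E\to B$ is that of $A\to\Le A$, so $\Le E\simeq B$. These equivalences are natural and compatible with $\varphi$. Together with the first assertion, this shows that the fibre product is an inverse functor.
\end{proof}

\subsection{The converse in characteristic $p$}

\begin{thm}\label{thm:charp}
Suppose that $S$ is an $\F_p$-scheme, and let $E\in\MS_S$ with $E[1/p]=0$. Then $E$ is \'etale if and only if $\LA E=0$.
\end{thm}

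\begin{proof}
One implication is Theorem \ref{thm:descent}. Suppose that $E$ is \'etale. The fibre of $E\to\LA E$ is \'etale by the same theorem, so $\LA E$ is \'etale too. Since $(\LA E)[1/p]=0$, it is enough to show that $F=(\LA E)/p$ vanishes. This is the well-known Artin--Schreier argument (see \cite{BH}), which we recall.

Let $Y\in\Sm_S$, and let $\pi\colon\A^1_Y\to\A^1_Y$ be the Artin--Schreier cover, with group $G=\Z/p$. Put $\cG=\pi_*\pi^*F_q$ on the small \'etale site of $\A^1_Y$. The presheaf $\cG^{hG}=F_q$ is a hypersheaf. So is the presheaf of homotopy orbits $\cG_{hG}$, by Lemma \ref{lem:ss}, case (b). The norm $\cG_{hG}\to\cG^{hG}$ is an equivalence wherever $\pi$ is split, hence everywhere.

By $\A^1$-invariance, $\cG(\A^1_Y)$ is $M=F_q(Y)$ with the trivial action, and the map $M^{hG}\to M$, which is $\pi^*$, is an equivalence. The composite
\[
M\to M_{hG}\xrightarrow{\ \simeq\ }M^{hG}\xrightarrow{\ \simeq\ }M
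\]
is multiplication by $p$, and its first arrow is split injective. So $p$ is injective on $\pi_*M$. As $\pi_*M$ is killed by $p^2$, we get $M=0$.
\end{proof}

\section{Homology as cohomology with compact supports}\label{sec:compact}

In this section $S$ is noetherian of finite dimension.

\subsection{Levelwise extension by zero}
For $\tau\in\{\Nis,\et\}$, let $\Shv_\tau$ denote $\tau$-hypersheaves of spectra, and put $L_{\Nis}=\mathrm{id}$. Let $e\colon X\to P$ be an \'etale morphism in $\Sm_S$. We write $e_!^\tau$ for the left adjoint of the restriction $\Shv_\tau(\Sm_P)\to\Shv_\tau(\Sm_X)$. For $Y\in\Sm_P$, let $e_Y\colon Y_X\to Y$ be the base change of $e$.

\begin{lemma}\label{lem:levelwise}
\begin{enumerate}
\item For $\cG\in\Shv_\tau(\Sm_X)$, the restriction of $e^\tau_!\cG$ to the small site of $Y$ is $e_{Y!}(\cG|_{Y_X})$.
\item Let $E\in\MS_X$, assumed \'etale if $\tau=\et$. The sheaves $e_!^\tau E_q$ form a lax spectrum $e_!^\tau E$, with a natural map $e_!^\tau E\to L_\tau e_\sharp E$. This map is an equivalence if $e^\tau_!E$ satisfies \textup{(M1)} and \textup{(M2)}.
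\end{enumerate}
\end{lemma}

\begin{proof}
Every $P$-morphism $s\colon Y\to X$ is smooth, because $e$ is \'etale. So the left Kan extension of $\cG$ is the presheaf $Y\mapsto\bigoplus_s\cG(Y,s)$. The same formula defines $e_{Y!}$ on presheaves on the small site. Hypersheafification commutes with restriction to small sites, which gives (1).

The functor $e_!^\tau$ satisfies the projection formula. Hence the adjunction extends levelwise to lax spectra of $\tau$-hypersheaves. For $F\in\MS_P$, \'etale if $\tau=\et$, we get
\[
\map(e_!^\tau E,F)\simeq\map(E,e^*F)\simeq\map(L_\tau e_\sharp E,F).
\]
Assertion (2) follows by the Yoneda lemma.
\end{proof}

Fix $m\geq1$ such that the residue fields of $S$ have bounded $\ell$-cohomological dimension for each prime $\ell\mid m$. The same then holds for each $S$-scheme of finite type. The condition is automatic if $S$ is an $\F_p$-scheme and $m$ is a power of $p$.

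\begin{prop}\label{prop:shriek}
Let $E\in\MS_X^{\et}$ with $E[1/m]=0$. Then $e_!^{\et}E$ is a motivic spectrum, and hence $e_!^{\et}E\simeq\Le e_\sharp E$.
\end{prop}

\begin{proof}
Let $g\colon Z\to Y$ be a morphism in $\Sm_P$, with base change $g_X\colon Z_X\to Y_X$. By adjunction, the unit $E\to e^*e_!^{\et}E$ gives a map of hypersheaves on $Y_{\et}$
\begin{equation}\label{eq:exchange}
e_{Y!}\,g_{X*}(E_q|_{Z_X})\longrightarrow g_*\bigl((e_!^{\et}E_q)|_Z\bigr).
\end{equation}
It is natural in the $Y$-scheme $Z$. It is compatible with the bonding maps, because the unit is a map of lax spectra. If $g$ is proper, it is an equivalence by Lemmas \ref{lem:levelwise}(1) and \ref{lem:pbc}.

Condition (M1), imposed on all \'etale $Y$-schemes at once, says that a certain sequence of sheaves on $Y_{\et}$ is a fibre sequence. Its terms are direct images along $\mathrm{id}_Y$ and along $\P^1_Y\to Y$. Likewise, condition (M2) for a closed immersion $C\subset Y$ says that a certain square of sheaves on $Y_{\et}$ is cartesian. Its terms are direct images from $Y$, from $C$, from the blow-up and from the exceptional divisor.

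All these schemes are proper over $Y$, and blowing up commutes with \'etale base change. By \eqref{eq:exchange}, the two diagrams for $e_!^{\et}E$ over $Y$ are therefore obtained by applying the exact functor $e_{Y!}$ to the diagrams for $E$ over $Y_X$. So (M1) and (M2) for $E$ imply them for $e_!^{\et}E$.
\end{proof}

\subsection{Duality for open schemes}

\begin{thm}\label{thm:compact}
Suppose that $f\colon P\to S$ is smooth and projective, and let $E\in\MS_S^{\et}$ with $E[1/m]=0$. For $Y\in\Sm_S$ and $q\in\Z$,
\[
\bigl(\Le(X_+\otimes E)\bigr)_q(Y)\simeq\Gamma_{\et}\bigl(P\times_SY,\ e_!(\Sigma^{\Omega_{X/S}}E_X)_q\bigr).
\]
If $E\in\cN_S$, then $X_+\otimes E$ is already \'etale.
\end{thm}

\begin{proof}
Replacing $E$ by $T^q\otimes E$, we may take $q=0$. We have $X_+\otimes E=f_\sharp e_\sharp E_X$, so by composition of left adjoints
\[
\Le(X_+\otimes E)\simeq\Le f_\sharp\Le e_\sharp E_X .
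\]
By Theorem \ref{thm:quoted}(2) and the projection formula,
\[
f_\sharp\Le e_\sharp E_X\simeq f_*\Sigma^{\Omega_f}\Le e_\sharp E_X\simeq f_*\Le e_\sharp\Sigma^{\Omega_{X/S}}E_X .
\]
This object is \'etale, so the outer $\Le$ has no effect. Its levels are given by Proposition \ref{prop:shriek} and Lemma \ref{lem:levelwise}(1). The last assertion follows from Theorem \ref{thm:descent}, since $\cN_S$ is an ideal.
\end{proof}

If $e$ is separated, the right-hand side is the cohomology of $Y$ with coefficients in the direct image with compact supports along $X\times_SY\to Y$. Combining the two main theorems, we compute the generators of $\cN_S$ modulo $m$, with no hypothesis on $E$.

\begin{cor}
Let $E\in\MS_S$ be arbitrary, put $F=\Le E/m$, and let $j\colon\A^1\hookrightarrow\P^1$. Then
\[
(\cR\otimes E/m)_q(Y)\oplus F_q(Y)\simeq\Gamma_{\et}(\P^1_Y,j_!F_{q+1}).
\]
\end{cor}

\begin{proof}
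By Theorem \ref{thm:descent}, $\cR\otimes E/m\simeq\Le(\cR\otimes E/m)\simeq\Le(\cR\otimes F)$. Now use $\A^1_+=\cR\oplus1$, the triviality of $\Omega_{\A^1}$, and Theorem \ref{thm:compact}.
\end{proof}

\section{Logarithmic Suslin homology}\label{sec:suslin}

Let $k$ be a perfect field. The motivic cohomology spectrum $H\in\SH(k)\subset\MS_k$ is an oriented commutative ring spectrum with levels $H_q=\Z(q)[2q]$.

\subsection{Complements of normal crossing divisors}
Let $f\colon\Xb\to\Spec k$ be smooth and projective of pure dimension $d$. Let $D=D_1\cup\dots\cup D_r$ be a simple normal crossing divisor, with complement $j\colon X\hookrightarrow\Xb$. Ambidexterity and the Thom isomorphism give $X_+\otimes H\simeq T^d\otimes f_*j_\sharp H_X$. So for $Y\in\Sm_k$ and $q\geq-d$, Lemma \ref{lem:levelwise} provides a map
\[
\gamma\colon R\Gamma_{\Nis}\bigl(\Xb\times Y,\ j_!\Z(d+q)\bigr)[2d+2q]\longrightarrow(X_+\otimes H)_q(Y).
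\]

\begin{thm}\label{thm:suslin}
The map $\gamma$ is an equivalence modulo every integer $m\geq1$. In particular, $h_i(X,\Z/m)\cong H^{2d-i}_{\Nis}(\Xb,j_!\Z/m(d))$.
\end{thm}

\begin{proof}
Call $E\in\MS_k$ \emph{good} if $j^{\Nis}_!E_X$ is a motivic spectrum. Good objects are closed under shifts and extensions. By Lemma \ref{lem:levelwise}(2), it is enough to show that $H/\ell$ is good for every prime $\ell$.

\emph{Step 1.} Call $E$ \emph{rigid} if $E_q(R)\to E_q(\kappa)$ is an equivalence for every $q$ and every henselian local ring $R$ of a smooth $k$-scheme, with residue field $\kappa$. We claim that rigid objects are good.

For $I\subset\{1,\dots,r\}$ let $i_I\colon D_I=\bigcap_{a\in I}D_a\to\Xb$, with $D_\emptyset=\Xb$. Let $E'\in\MS_{\Xb}$ be the total fibre of the cube $I\mapsto i_{I*}E_{D_I}$. It restricts to $E_X$ on $X$, so there is a map $j_!^{\Nis}E_X\to E'$, which is an equivalence over $X$.

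Let $R$ be a henselian local ring of a smooth $\Xb$-scheme, whose closed point lies over some $D_a$. The stalk of the source at $R$ is zero. That of the target is the total fibre of the cube $I\mapsto E_q(R_I)$, where $\Spec R_I=\Spec R\times_{\Xb}D_I$. For $a\notin I$, the rings $R_I$ and $R_{I\cup\{a\}}$ are either both zero, or both henselian local rings of smooth $k$-schemes with the same residue field. So the edges in the direction $a$ are equivalences, and the total fibre vanishes. Hence $j_!^{\Nis}E_X\simeq E'$.

\emph{Step 2.} Suppose that $\ell$ is invertible in $k$. By the Beilinson--Lichtenbaum isomorphism \cite{Voe}, $H^i(R,\Z/\ell(q))$ is $H^i_{\et}(R,\mu_\ell^{\otimes q})$ for $i\leq q$ and is zero for $i>q$. So $H/\ell$ is rigid.

\emph{Step 3.} Suppose that $\ell=p$ is the characteristic of $k$. By Geisser--Levine \cite{GL}, $H/p$ has levels $\Omega^q_{\log}[q]$. Let $E$ be its levelwise \'etale sheafification. It is a motivic spectrum, by the projective bundle and blow-up formulas for $H^*_{\et}(-,\Omega^q_{\log})$ \cite{Gros}.

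By Proposition \ref{prop:shriek}, $j_!^{\et}E_X$ is a motivic spectrum. The map $j_!^{\Nis}E_X\to j_!^{\et}E_X$ is an equivalence over $X$. On a henselian local ring with closed point over $D$, both sides vanish, since the \'etale cohomology of such a ring is that of its closed point. So $E$ is good.

It remains to see that the cofibre of $H/p\to E$ is rigid. On $R$, its $q$-th level is a shift of
\[
H^1_{\et}(R,\Omega^q_{\log})=\operatorname{coker}\bigl(1-C^{-1}\colon\Omega_R^q\to\Omega^q_R/d\Omega_R^{q-1}\bigr).
\]
The rigidity of this group is well known (see \cite{CMM}). Indeed, $\Omega^*_R\to\Omega_\kappa^*$ is surjective. Modulo exact forms, its kernel is spanned by forms $a\omega$, with $a$ in the maximal ideal and $\omega$ a product of logarithmic forms. By Hensel's lemma $a=z-z^p$ for some $z\in R$, and then $a\omega=(1-C^{-1})(z\omega)$.
\end{proof}

\begin{example}\label{ex:curves}
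Let $\mathcal K_d=\mathcal H^d(\Z(d))$ be the Milnor $K$-sheaf. Since $\Xb_{\Nis}$ has cohomological dimension at most $d$,
\[
h_0(X,\Z/m)\cong H^d_{\Nis}(\Xb,j_!\mathcal K_d/m).
\]
This is a henselian, uncompleted form of the id\`ele class group of Kato and Saito \cite{KS}. In characteristic $p$ we get $h_i(X,\Z/p^r)\cong H^{d-i}_{\Nis}(\Xb,j_!W_r\Omega^d_{\log})$.

Let $X$ be a connected affine curve with function field $K$, and let $K_x^h$ be the henselization of $K$ at $x$. Then $R\Gamma_{\Nis}(\Xb,j_!\G_m)$ is concentrated in degree $1$, where it equals
\[
C^h(X)=\Bigl(\bigoplus_{x\in X_{(0)}}\Z\oplus\bigoplus_{x\in D}K_x^{h\times}\Bigr)\Big/K^\times .
\]
So $h_*(X,\Z/m)$ is the homology of $C^h(X)\otimes^L\Z/m$. The groups $\Pic(\Xb,nD)$, from which $\Alb^{\log}(X)$ is built, are the quotients of $C^h(X)$ by the higher unit groups at $D$.
\end{example}

\subsection{Some computations for the affine line}
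Let $a\colon\A^1=\Spec k[x]\to\Spec k$ be the structure map, and put $t=1/x$. The henselization $k[t]^h$ at $t=0$ is the ring of power series that are algebraic over $k(t)$. Let $K^h$ be its fraction field, and put $W^h=1+tk[t]^h$. Then
\[
C^h(\A^1)=K^{h\times}/k^\times=t^{\Z}\times W^h,
\]
and we have the map $\gamma\colon C^h(\A^1)\to h_0(\A^1,\Z)=\pi_0\map(1,\A^1_+\otimes H)$. Its target is a ring, through the multiplication of $\A^1$.

Let $\Hdg\in\MS_k$ be the ring spectrum with levels $\Omega^q[q]$. It is an $H$-algebra by means of the maps $\Z(q)[2q]\to\mathcal K_q[q]\xrightarrow{\dlog}\Omega^q[q]$. For $n\geq0$, the function $x^n$ is a map $\A^1_+\to\Hdg$, and so it defines a \emph{ghost component}
\[
\gh_n\colon h_0(\A^1,\Z)\to k .
\]
This is a ring homomorphism, because $(xy)^n=x^ny^n$. The map $\gh_0$ is the image in $k$ of the degree $h_0(\A^1,\Z)\to\Z$.

\begin{lemma}\label{lem:ghost}
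There is a sign $c=\pm1$ such that for all $g\in K^{h\times}$ and $n\geq0$,
\[
\deg\gamma(g)=c\ord_t(g),\qquad\gh_n\gamma(g)=c\Res_{t=0}(t^{-n}\dlog g).
\]
\end{lemma}

\begin{proof}
We trivialize $\Omega_{\A^1}$ by $dx$. For any $B\in\MS_{\A^1}$, ambidexterity and Lemma \ref{lem:levelwise} then give a map, natural in $B$,
\[
\gamma_B\colon H^0_{\Nis}(\P^1,j_!B_1)\to\pi_0\map(1,a_\sharp B).
\]
For $B=a^*H$ it is $\gamma$.

Let $E$ be $H$ or $\Hdg$, and let $\lambda_E$ be the composite of $\gamma_{a^*E}$ with the map induced by the counit $a_\sharp a^*E\to E$. This counit factors through $f_\sharp f^*E\simeq f_*\Sigma^{\Omega_f}f^*E$, where $f\colon\P^1\to\Spec k$. The Thom isomorphism $\Sigma^{\Omega_f}f^*E\simeq T\otimes f^*E$ restricts on $\A^1$ to the one given by $dx$. Hence $\lambda_E$ factors through $H^0_{\Nis}(\P^1,E_1)$.

For $E=H$ this group is $\Pic(\P^1)$. So $\deg\gamma(g)=c\ord_t(g)$ for some integer $c$. By Theorem \ref{thm:suslin}, $\deg\circ\gamma$ is surjective modulo every $m$, so $c=\pm1$.

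For $E=\Hdg$ the group is $H^1(\P^1,\Omega^1)$, and $\lambda_{\Hdg}$ is $k$-linear by naturality. So there is $c'\in k$ such that $\lambda_{\Hdg}$ sends the class of $\omega\in\Omega^1_{K^h/k}$ in $H^1(\P^1,j_!\Omega^1)$ to $c'\Res\omega$. Naturality with respect to $x^n\dlog\colon a^*H\to a^*\Hdg$ now gives $\gh_n\gamma(g)=c'\Res(t^{-n}\dlog g)$. Taking $n=0$ and $g=t$ shows that $c'=c$.
\end{proof}

We write $\tilde h_i(\A^1,-)$ for reduced homology, defined with $\cR$ in place of $\A^1_+$. For $n\geq1$, the map $\gh_n$ kills the origin, so it factors through $\tilde h_0$.

\begin{thm}\label{thm:line}
Let $k$ be perfect of characteristic $p$, and let $r\geq1$.
\begin{enumerate}
\item We have $\tilde h_i(\A^1,\Z/p^r)=0$ for $i\neq0$, and
$\tilde h_0(\A^1,\Z/p^r)=\tilde h_0(\A^1,\Z)/p^r\cong W^h/p^r$.
\item The maps $\gh_n$, for $p\nmid n$, identify the ring $\tilde h_0(\A^1,\Z/p)$ with the ring of sequences $(b_n)_{p\nmid n}$ in $k$ such that $\sum b_nt^n$ is algebraic over $k(t)$, under termwise operations.
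\item If $k$ is finite, these are exactly the $p$-automatic sequences.
\end{enumerate}
\end{thm}

\begin{proof}
The group $C^h(\A^1)$ is torsion free. By Example \ref{ex:curves}, $h_i(\A^1,\Z/p^r)=0$ for $i\neq0$, and the composite
\[
C^h(\A^1)/p^r\to h_0(\A^1,\Z)/p^r\hookrightarrow h_0(\A^1,\Z/p^r)
\]
is bijective. Hence both arrows are bijective. By Lemma \ref{lem:ghost}, $W^h/p^r$ corresponds to the kernel of the degree, and this kernel maps isomorphically to reduced homology. This proves (1).

By Lemma \ref{lem:ghost}, for $g\in W^h$ we have $\sum_{n\geq1}\gh_n(\gamma(g))t^n=c\,tg'/g$. The field $K^h$ has $p$-basis $t$, so the kernel of $\dlog$ consists of the $p$-th powers. By Cartier's theorem \cite[Thm.~9.2.2]{GS}, a form in $\Omega^1_{K^h}$ is logarithmic if and only if it is fixed by the Cartier operator. If $\dlog g$ is regular at $t=0$, then $p$ divides $\ord_t(g)$, and $g$ can be moved into $W^h$ by a $p$-th power. So $g\mapsto tg'/g$ is a bijection from $W^h/p$ to the set of algebraic series $\Phi=\sum_{n\geq1}b_nt^n$ with $b_{pn}=b_n^p$ for all $n$.

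For such a series, $\Psi=\sum_{p\nmid n}b_nt^n$ equals $\Phi-\Phi^p$, so it is algebraic. Conversely, an algebraic series $\Psi$ supported on exponents prime to $p$ comes from the unique series $\Phi=\sum_{i\geq0}\Psi^{p^i}$, which is algebraic by the same equation. This proves (2). Assertion (3) is Christol's theorem \cite{CKMR}: over a finite field of characteristic $p$, a power series is algebraic if and only if its coefficients form a $p$-automatic sequence.
\end{proof}

\begin{remark}
For finite $k$, the spectrum of $\tilde h_0(\A^1,\Z/p)$ is thus the Stone space of the Boolean algebra of $p$-automatic sets of positive integers prime to $p$. The generalized Jacobians of $(\P^1,n\infty)$ see only its isolated points, namely the integers themselves.
\end{remark}

Finally, we show that Theorem \ref{thm:suslin} does not extend to rational coefficients.

\begin{prop}\label{prop:rational}
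For every $\varphi\in k[z_1^{\pm1},\dots,z_s^{\pm1}]$ there is a class in $h_0(\A^1,\Z)$ whose $n$-th ghost component is the constant term of $\varphi^n$, for all $n$. If $k$ has characteristic zero, the map $\gamma\otimes\Q\colon C^h(\A^1)_\Q\to h_0(\A^1,\Z)_\Q$ is not surjective.
\end{prop}

\begin{proof}
The Mayer--Vietoris boundary of $\P^1$ gives a map $\partial\colon T[-1]\to\G_{m+}$. The morphism $\varphi\colon\G_m^s\to\A^1$ and the symbol $\{z_1,\dots,z_s\}$ give a map
\[
(\G^s_m)_+\to\A^1_+\otimes H\otimes(T[-1])^{\otimes s}.
\]
Composing with $\partial^{\otimes s}$ and cancelling the invertible factor, we get a class in $h_0(\A^1,\Z)$. Its $n$-th ghost component is the \v Cech class of $\varphi^n\dlog z_1\wedge\dots\wedge\dlog z_s$ in $H^s((\P^1)^s,\Omega^s)=k$. This is the constant term of $\varphi^n$, up to a sign independent of $n$.

For $\varphi=(z_1+z_1^{-1})(z_2+z_2^{-1})$, the generating series of the constant terms is $\sum\binom{2n}{n}^2t^{2n}$. In characteristic zero it is transcendental, because $\binom{2n}{n}^2\sim16^n/(\pi n)$ forces logarithmic growth at $t=1/4$. By Lemma \ref{lem:ghost}, the ghost series of any class in the image of $\gamma\otimes\Q$ is algebraic.
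\end{proof}

In characteristic $p$, Proposition \ref{prop:rational} and Theorem \ref{thm:line} imply that the same generating series are algebraic. This recovers a case of Furstenberg's theorem on diagonals \cite{Fur}.

\subsection{Open questions}
Our results determine the homology of $\A^1$ up to uniquely divisible groups. Proposition \ref{prop:rational} suggests that the remainder is related to periods of families of varieties.

\begin{qn}
In characteristic zero, is $(\gh_n)_{n\geq1}$ injective on $\tilde h_0(\A^1,\Z)$? Which power series occur in its image?
\end{qn}

\begin{qn}
Does Theorem \ref{thm:suslin} hold in the category of effective log motives of \cite{BPO}?
\end{qn}

\appendix
\section{\'Etale hypersheaves of spectra}\label{sec:appendix}

The arguments of this appendix are standard; compare \cite{CM}. Let $Y$ be noetherian of finite dimension. Its Nisnevich cohomological dimension is at most $\dim Y$, and equivalences of Nisnevich sheaves of spectra are detected on henselian stalks \cite[\S3]{CM}. Colimits of such sheaves are computed sectionwise.

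For a Nisnevich sheaf of spectra $\cF$ on $Y$, let $\cF^{\et}$ be its \'etale hypersheafification, and let $\pi_t^{\et}\cF$ be its \'etale homotopy sheaves. We consider two types of sheaves. Both are closed under colimits.
\begin{enumerate}
\item[(a)] The stalks of $\pi_*^{\et}\cF$ at geometric points of characteristic $p$ are $\Z_{(p)}$-modules, where $\Z_{(0)}=\Q$.
\item[(b)] The stalks of $\pi_*^{\et}\cF$ are $m$-power torsion. Here $m$ is a fixed integer such that the residue fields of $Y$ have bounded $\ell$-cohomological dimension for all $\ell\mid m$.
\end{enumerate}

\begin{lemma}\label{lem:ss}
For each type there is an integer $N$ with the following property. Let $\cF$ be of that type, and let $U$ be an \'etale $Y$-scheme of finite type, or a henselization or strict henselization of one. Then there is a natural, strongly convergent spectral sequence
\[
E_2^{s,t}=H^s_{\et}(U,\pi_t^{\et}\cF)\Longrightarrow\pi_{t-s}\cF^{\et}(U),\qquad E_2^{s,t}=0\text{ for }s>N.
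\]
Moreover, \'etale hypersheaves of each type are closed under sectionwise colimits.
\end{lemma}

\begin{proof}
Let $\epsilon\colon Y_{\et}\to Y_{\Nis}$ be the change of site. The stalks of $R^s\epsilon_*\pi_t^{\et}\cF$ are Galois cohomology groups of residue fields. In case (b), they vanish above a fixed degree by hypothesis. In case (a), they vanish for $s>2$, because a field of characteristic $p$ has strict $p$-cohomological dimension at most $2$ \cite[I.3.2 and II.2.2]{Serre}. The Leray spectral sequence gives the bound $N$.

Let $\widehat\cF$ be the limit of the Postnikov tower of $\cF^{\et}$. By the bound, the tower of groups $\pi_i((\tau_{\leq n}\cF^{\et})(U))$ is constant for $n>i+N$, uniformly in $U$. This gives the spectral sequence with abutment $\pi_*\widehat\cF(U)$ for $U$ of finite type, and then for the other $U$ by passing to the colimit. Taking $U$ strictly henselian, we see that $\cF^{\et}\to\widehat\cF$ is an equivalence on stalks. Both are hypersheaves, so it is an equivalence.

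\'Etale cohomology of $U$ commutes with direct sums. By the spectral sequence, so does $\cF\mapsto\cF^{\et}(U)$ on sheaves of a given type. This functor is also exact, and the last assertion follows.
\end{proof}

\begin{lemma}\label{lem:pbc}
Let $Y$ and $m$ be as in \textup{(b)}. Let $g\colon Z\to Y$ be proper and $e\colon Y'\to Y$ \'etale of finite type, with base changes $g'$ and $e'$. For an \'etale hypersheaf $\cF$ of type \textup{(b)} on $Z\times_YY'$, the exchange map $e_!g'_*\cF\to g_*e'_!\cF$ is an equivalence.
\end{lemma}

\begin{proof}
The functors $e_!$ and $e'_!$ are $t$-exact. Sheafifying Lemma \ref{lem:ss}, we get strongly convergent spectral sequences for the homotopy sheaves of both sides. On $E_2$-terms the map is
\[
e_!R^sg'_*A\to R^sg_*e'_!A,\qquad A=\pi_t^{\et}\cF .
\]
The proper base change theorem holds for all torsion sheaves, including $p$-torsion sheaves in characteristic $p$ \cite[XII, 5.1]{SGA4}. It identifies the stalks of both sides at a geometric point $\bar y$ with $\bigoplus_{\bar y'}H^s_{\et}(Z_{\bar y'},A)$, where $\bar y'$ runs over the lifts of $\bar y$ to $Y'$. Under these identifications the map is the identity.
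\end{proof}

\end{document}
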